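\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Map}{Map}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Simplifying fronts with $C^1$ control]{The simplification of Lagrangian and Legendrian singularities with $C^1$ control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a $C^1$-close, relative and parametric $h$-principle for the tangencies of a Lagrangian or Legendrian embedding with a Lagrangian or Legendrian foliation. It applies to every open class of singularities which contains the pleats. Each formal solution is realized by a $C^0$-small Hamiltonian isotopy whose tangent planes stay as close as desired to the given tangential rotation. In dimension at least two, the hypothesis on the pleats is necessary.
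\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Overview}
Let $M$ be a symplectic $2n$-manifold or a co-oriented contact $(2n+1)$-manifold, with a Lagrangian or Legendrian foliation $\cF$. Let $L$ be a closed $n$-manifold. All embeddings $f:L\to M$ will be Lagrangian or Legendrian. We write $\Lambda\to M$ for the Lagrangian Grassmannian and $G(df):L\to\Lambda$ for the Gauss map. The \emph{corank} of a plane is the dimension of its intersection with $T\cF$.

\'Alvarez-Gavela proved in \cite{AG2} that if $G(df)$ can be rotated until it is transverse to $\cF$, then a $C^0$-small Hamiltonian isotopy reduces the tangencies of $f$ to nested double folds. That isotopy bends $L$ back on itself many times, so it gives no control on the tangent planes, however small the rotation. In this paper we obtain such control, and we determine the classes of singularities for which it can be obtained. The precise statements are Theorems \ref{main} and \ref{sharp}. Two consequences can be stated at once.

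\begin{corollary}\label{pleats}
Let $\cU\subset\Lambda$ be open. Suppose that $G(df)$ is homotopic, through maps $L\to\cU$ covering $f$, to a field of planes of corank at most one, for instance to a field transverse to $\cF$. Then there is a $C^0$-small Hamiltonian isotopy $\varphi_t$ such that the Gauss map of $\varphi_t\circ f$ lies in $\cU$ for all $t$, and $\varphi_1\circ f$ has only folds and pleats.
\end{corollary}

\begin{corollary}\label{hessian}
Let $k\geq1$ and let $X_k$ be the space of symmetric $n\times n$ matrices of nullity at most $k$. The Hessian gives a weak homotopy equivalence
\[ \{u\in C^\infty(T^n):\ \Hess u\in X_k\text{ everywhere}\}\longrightarrow\Map(T^n,X_k). \]
\end{corollary}

\subsection{Classes of singularities}
A \emph{chart of type $r$} is a Darboux chart, with $q=(\hat q,s)\in\bR^{n-r}\times\bR^r$ and dual coordinates $p=(\hat p,p_s)$, in which the leaves of $\cF$ are the planes where $\hat q$ and $p_s$ are constant, or their Legendrian lifts. A plane is \emph{graphical} in the chart if it projects isomorphically to the $q$-space. It is then the graph of a symmetric matrix, and its corank is the nullity of the $ss$-block. By the local normal form of $\cF$ and linear algebra, each plane of corank at most $r$ is graphical in some chart of type $r$.

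A germ of Lagrangian or Legendrian submanifold with graphical tangent plane is the graph of $du$ or $j^1u$ near a point $(\hat q_0,s_0)$. Its \emph{generating function} is $s\mapsto u(\hat q_0,s_0+s)$ minus its affine part. Its \emph{type} is the generating function taken up to changes of coordinates, addition of nondegenerate quadratic forms in new variables and, in the contact case, multiplication by positive functions. The type does not depend on the chart \cite[\S\S19--20]{AGV}. A \emph{fold} has type $s^3$. There are two kinds of \emph{pleats}, of types $s^4$ and $-s^4$. No versality condition is imposed.

Fix $m\geq4$, and let $J$ be the bundle of $(m-1)$-jets of Lagrangian or Legendrian submanifolds of $M$. In a chart, its fibre coordinates are the derivatives of $u$ of orders $2,\dots,m$. The projection $J\to\Lambda$ is a bundle with Euclidean fibres.

\begin{definition}
A \emph{class} is a nonempty open set $\cR\subset J$ such that the type of a germ determines whether its jet lies in $\cR$.
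\end{definition}

For example, one may bound the corank, bound the Milnor number, or allow any finite list of simple singularities which is closed under adjacency. Every class contains the jets transverse to $\cF$, and a class containing pleats contains the folds.

\subsection{Main results}
We include parameters from the start. Let $Z$ be a compact manifold, $V=Z\times L$, and $A\subset V$ a closed set containing $\partial V$. A family of embeddings is written as a map $f:V\to M$. Distances refer to fixed Riemannian metrics.

\begin{definition}
A \emph{formal solution} of $\cR$ is a triple $(f,G_t,F)$. Here $f$ is a family of embeddings, $G_t:V\to\Lambda$ is a homotopy of maps covering $f$ with $G_0=G(df)$, called the \emph{rotation}, and $F:V\to\cR$ is a lift of $G_1$. The path $t\mapsto G_t(x)$ is the \emph{track} of $x$. The formal solution is \emph{aligned} where the tracks are constant, and \emph{holonomic} where in addition $F$ is the jet of $f$.

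An \emph{$\ve$-deformation} is a path of formal solutions $(f_\nu,G_{\nu,t},F_\nu)$, starting at $(f,G_t,F)$, such that:
\begin{itemize}
\item $f_\nu$ is obtained from $f$ by a family of compactly supported Hamiltonian isotopies which move points by less than $\ve$;
\item for all $x,\nu,t$, the plane $G_{\nu,t}(x)$ is within $\ve$ of some point of the original track of $x$.
\end{itemize}
\end{definition}

The second condition applies in particular to the tangent planes $G_{\nu,0}=G(df_\nu)$. This is the meaning of $C^1$ control.

\begin{theorem}\label{main}
Let $\cR$ be a class containing both kinds of pleats, and let $(f,G_t,F)$ be a formal solution of $\cR$ which is holonomic near $A$. For every $\ve>0$ there is an $\ve$-deformation, fixed near $A$, which ends at a holonomic solution.
\end{theorem}

\begin{corollary}\label{whe}
Let $\cR$ be such a class and let $\cU\subset\Lambda$ be open. Consider the space of embeddings $L\to M$ with tangent planes in $\cU$ and jets in $\cR$. Its inclusion into the space of formal solutions of $\cR$ with rotation in $\cU$ is a weak homotopy equivalence.
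\end{corollary}

The hypothesis cannot be weakened. In particular, the conclusion of \cite{AG2} that only folds remain is incompatible with $C^1$ control.

\begin{theorem}\label{sharp}
Let $n\geq2$ and let $M$ be $T^*T^n$ or $J^1T^n$. For each kind of pleat there are a foliation $\cF$ and a formal solution, without parameters and with $G_1\pitchfork\cF$, for which the conclusion of Theorem \ref{main} fails in every class omitting that kind of pleat.
\end{theorem}

\subsection{Surgery, wrinkling and moderate singularities}
The first $h$-principle for these tangencies is due to Entov \cite{En}, who treated corank one by surgery. His discussion of Arnold's Lagrangian collapse already shows that $C^0$-small and $C^1$-small isotopies behave differently. The paper \cite{AG2}, which is the closest to ours, removed the restriction on the corank of $f$ by adapting the wrinkled embeddings of \cite{EM3}. Besides the theorem quoted above and its version for families, it proves the existence of solutions in the class of corank at most one. Theorem \ref{main} adds the control of the tangent planes, all the other classes, and the homotopy type of the space of solutions.

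Later work has gone in other directions. The homotopical problem is solved for spheres in \cite{AD}. The homotopical hypothesis is removed in \cite{AEN}, at the price of making $L$ singular. Higher jet spaces are studied in \cite{PT}. For a survey see \cite{AG3}.

For functions and maps, the models for Corollary \ref{whe} are the theorems on moderate singularities of Igusa \cite{Ig}, Vassiliev \cite{Va}, Eliashberg and Mishachev \cite{EM1}, and Kupers \cite{Ku}. Those concern singularities whose codimension is at least $n+2$. The ones excluded here may have codimension three for every $n$.

\subsection{Idea of the proof and outline}
Section \ref{sec:corr} constructs a corrugation which adds a rank one form to the Hessian outside a union of small isolated cells. In Section \ref{sec:loc} we iterate it to carry out the rotation outside such cells. This is a form of holonomic approximation \cite{EM2,AG1} with control in the cutoff region. The decomposition into rank one steps comes from convex integration and is used in the same way in \cite[\S3]{AG2}.

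Because the cells are isolated, a choice can be made in each of them with no regard for continuity. In Section \ref{sec:corank} we use this to lower the corank. Each cell has two available corrugations, and at least one of them avoids the top corank.

In Section \ref{sec:jets} we make the higher jets holonomic, one Boardman stratum \cite{Bo} at a time. An induction of this kind was used for smooth maps by Ando \cite{An}. To keep the perturbation small we first make the stratum almost horizontal, again by means of isolated cells. The folds need a separate argument, and this is the only place where the hypothesis on pleats is used. Section \ref{sec:proof} combines these steps in an induction on the corank.

\section{Corrugations}\label{sec:corr}

\subsection{Graphical perturbations}
We say that a property can be achieved \emph{by a deformation} if it can be achieved by an $\ve$-deformation for every $\ve>0$. Such statements can be concatenated. The letter $B$ always denotes a closed set containing $A$. Continuous data are tacitly smoothed.

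Charts will include local coordinates $z$ on $Z$. Suppose that $G(df)$ is graphical in one chart over an open set $\Omega\subset V\setminus A$. Then $(z,q\circ f)$ is a local diffeomorphism from $\Omega$ to Euclidean space, which we use as coordinates. For a function $h$ with compact support in $\Omega$, let $f+h$ be obtained by adding $\partial_qh$ to $p$, and $h$ to the remaining coordinate in the contact case. The matrix of the tangent plane changes by $\Hess h$, the Hessian in $q$.

If the support lies in a fixed compact set and $\|h\|_{C^1}$ is small enough, then $f+\nu h$, $\nu\in[0,1]$, is induced by Hamiltonian isotopies which are as $C^0$-small as we wish. Indeed, extend $h$ to a fixed tubular neighborhood as a function of $(z,q)$, and cut it off. Planes and jets along $f$ can be carried to the new base points with an arbitrarily small change. Our conditions are open, so we do this without comment.

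\subsection{The periodic model}
A set is \emph{$\delta$-sparse} if it is a disjoint union of finitely many compact sets, its \emph{pieces}, of diameter less than $\delta$. If $E$ is $\delta$-sparse, then so is a small compact neighborhood of $E$. So is $E\cup E'$, provided $E'$ is $\delta'$-sparse with $\delta'$ small enough in terms of $E$.

\begin{lemma}\label{model}
In $\bR^D\times\bR$, with coordinates $(\hat x,s)$, there are a constant $K>0$ and a periodic, locally finite family of disjoint compact sets, called cells, with the following property. To each way of marking some of the cells there corresponds a smooth function $w$, with $C^2$-norm bounded independently of the marking, such that:
\begin{itemize}
\item $w_{ss}\geq1/2$ outside the cells, and $w_{ss}=1$ there if no cell is marked;
\item as quadratic forms, $w_{\hat x\hat x}\geq-K$ on unmarked cells and $w_{\hat x\hat x}\leq-3K$ on marked cells.
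\end{itemize}
\end{lemma}

\begin{proof}
Choose a lattice in $\bR^D$ such that the open unit balls about its points $a$ cover $\bR^D$, and a periodic partition of unity $\beta_a$ subordinate to these balls. For large $l$ we can assign heights $s_a\in\{1/l,\dots,l/l\}$ periodically, so that distinct points of equal height are more than $4$ apart. Put $\theta=1/(5l)$. The cells are
\[ \{|\hat x-a|\leq1,\ |s-s_a-i|\leq\theta\},\qquad i\in\bZ. \]
They remain disjoint when doubled about their centers. Let $\zeta$ be a $1$-periodic function with $\zeta''=1$ outside $\bZ+[-\theta,\theta]$. If no cell is marked, take $w=\sum_a\beta_a(\hat x)\zeta(s-s_a)$. Let $K$ bound the Hessian of this function.

For each marked cell we add a translate of $g(\hat x)\chi(s)$, chosen as follows. The function $\chi$ is supported in $(-2\theta,2\theta)$, is at least $1$ on $[-\theta,\theta]$, and has $\chi''\geq0$ for $|s|\geq\theta$. The function $g$ is supported in $|\hat x|<2$ and equals $2K(1-|\hat x|^2)$ on the unit ball. Since it vanishes on the unit sphere, we can arrange that $|g|\max|\chi''|\leq1/2$ outside the unit ball. Then $(g\chi)_{ss}\geq-1/2$ outside the cell and $(g\chi)_{\hat x\hat x}\leq-4K$ on it.
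\end{proof}

Let $(\hat x,s)$ be linear coordinates on $\Omega$, with $s$ a single coordinate, and let $c$ have compact support in $\Omega$. For small $\kappa,\rho>0$ put
\begin{equation}\label{corrugation}
h=c\,\kappa^2\rho^2\,w\big(\hat x/\rho,\ s/(\kappa\rho)\big).
\end{equation}
Then $\|h\|_{C^1}=O(\rho)$ and, uniformly in the marking,
\begin{equation}\label{second}
h_{ss}=c\,w_{ss}+O(\rho),\qquad h_{s\hat x}=c\kappa\,w_{s\hat x}+O(\rho),\qquad h_{\hat x\hat x}=c\kappa^2w_{\hat x\hat x}+O(\rho).
\end{equation}
As $\rho\to0$, the rescaled cells meet $\supp c$ in an arbitrarily sparse set.

\begin{lemma}\label{push}
There is a constant $K_0$, depending only on $\dim V$, such that the following hold for every $\eta>0$.
\begin{enumerate}
\item Let $c$ have compact support in $\Omega$ and let $s$ be a nonzero linear function of $q$. There is a function $h$ supported in $\supp c$ with $\|h\|_{C^1}<\eta$ and $|\Hess h|\leq K_0|c\,ds^2|+\eta$, such that $|\Hess h-c\,ds^2|<\eta$ outside an $\eta$-sparse subset of $\supp c$.
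\item Let $\alpha$ be a $1$-form with compact support in $\Omega$. There is a function $g$ supported in $\supp\alpha$ with $|g|<\eta$, such that $|dg-\alpha|<\eta$ outside an $\eta$-sparse subset of $\supp\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use \eqref{corrugation} with no marked cells. If $\alpha=c\,ds$ for one of the coordinates $s$, then $g=h_s$ proves (2). In general we add such functions, each on a much finer scale than the preceding ones.
\end{proof}

\section{Localizing a rotation}\label{sec:loc}

In this section and the next, $(f,G_t,F)$ is a formal solution of an arbitrary class $\cR$. It is aligned near $B$, and all deformations are fixed near $B$.

\subsection{Rotating outside a sparse set}

\begin{proposition}\label{localize}
For every $\delta>0$ there are a $\delta$-deformation to a formal solution $(f',G'_t,F')$, a $\delta$-sparse set $E\subset V\setminus B$, and a continuous function $\tau:V\to[0,1]$ equal to $1$ outside $E$, such that $F'$ is $\delta$-close to $F$ and $G'_t(x)$ is $\delta$-close to $G_{\tau(x,t)}(x)$. Here $\tau(x,t)=(1-t)\tau(x)+t$.
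\end{proposition}

\begin{proof}
Choose a finite partition of unity $\beta_j$ on $V$ and a subdivision of $[0,1]$ such that, for each $j$ and each subinterval, the planes $G_t(x)$ with $x\in\supp\beta_j$ are graphical in a single chart. Fix these charts. Now refine the subdivision, and pass from $G_t$ to $G_{t+\Delta}$ through the fields $G_{t+\Delta(\beta_1+\dots+\beta_j)}$. Two consecutive fields differ by a small matrix in one of the charts. Expand it in the basis $(dq_a+dq_b)^2$, $a\leq b$, and add one term at a time.

For any $\delta_0>0$ this gives plane fields $H_0=G_0,\dots,H_N=G_1$ and times $0=t_0\leq\dots\leq t_N=1$ with the following properties. The field $H_i$ is $\delta_0$-close to $G_t$ for $t\in[t_i,t_{i+1}]$. In one of the fixed charts $H_{i+1}-H_i=c_i\,ds_i^2$, where $c_i$ has compact support disjoint from $B$ and $|c_i\,ds_i^2|<\delta_0$.

We construct embeddings $f^i$, functions $\tau^i$ and $\delta$-sparse sets $E_i\subset V\setminus B$. Outside $E_i$ we will have $\tau^i=t_i$, and $G(df^i)$ will be $\eta_i$-close to $H_i$. Start with $f^0=f$, $\tau^0=0$, $E_0=\varnothing$ and $\eta_0=0$. At the $i$th step choose a $\delta$-sparse neighborhood $E_i^+\subset V\setminus B$ of $E_i$, and $\chi:V\to[0,1]$ equal to $0$ near $E_i$ and to $1$ outside $E_i^+$. Apply Lemma \ref{push}(1) to $f^i$ and $\chi c_i$, with accuracy at most $\eta$, and put
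\[ f^{i+1}=f^i+h,\qquad \tau^{i+1}=\tau^i+\chi\,(t_{i+1}-t_i). \]
Let $E_{i+1}$ be the union of $E_i^+$ and the new sparse set. We take the latter so fine that $E_{i+1}$ is $\delta$-sparse.

During this step nothing changes on $E_i$. Elsewhere the Gauss map stays within $K_1(\delta_0+\eta_i+\eta)$ of $H_i$, and we may take $\eta_{i+1}=K_1(\eta_i+\eta)$. The constant $K_1\geq2$ depends only on the rotation and the fixed charts. Choose $\delta_0\ll\delta$ and then $\eta\ll\delta_0K_1^{-N}$. This also ensures that $f^i$ is graphical where the lemma is applied.

Interpolating linearly and concatenating, we get families $f_\nu$ and $\tau_\nu$ such that $G(df_\nu)(x)$ is as close as we wish to $G_{\tau_\nu(x)}(x)$. Carry the jet $F(x)$ and the path $t\mapsto G_{(1-t)\tau_\nu(x)+t}(x)$ to the point $f_\nu(x)$, and perturb the path slightly so that it starts at $G(df_\nu)(x)$. This is the required deformation, with $\tau=\tau^N$ and $E=E_N$.
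\end{proof}

\subsection{Aligning a formal solution}
The velocity of a path of Lagrangian planes is a quadratic form. In a chart it is the derivative of the matrix. Call a path \emph{definite} if it is piecewise smooth and each of its one-sided velocities is positive or negative definite. A definite path is transverse to $\cF$ except at finitely many times. Indeed, in a chart of type $n$ the eigenvalues are strictly monotone on each side of any given time.

\begin{lemma}\label{definite}
By a deformation which changes only the rotation, we can make every track constant or definite.
\end{lemma}

\begin{proof}
Choose a compatible complex structure and replace $G_t(x)$ by $e^{i\beta(x)\theta(t)}G_t(x)$. Here $\beta$ vanishes near $B$ and equals $1$ wherever the track is not constant. The function $\theta$ is small and piecewise linear, vanishes at $0$ and $1$, and has only very steep slopes.
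\end{proof}

\begin{lemma}\label{align}
Let $\cR'\subset\cR$ be a class and let $C\subset V$ be compact. Suppose that on $C$ the section $F$ lies in $\cR'$, and all the planes $G_t$ lie in the image of $\cR'$ in $\Lambda$. Then by a deformation we can make the formal solution aligned near $C$, with $F(C)\subset\cR'$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{definite}. The track of each $x_0\in C$ then lifts to a path in $\cR'$ ending at $F(x_0)$. For a constant track take the constant lift. For a definite track the lift is constrained at only finitely many times. Extend it to lifts $\widetilde G_t(x)\in\cR'$ of the tracks over a compact neighborhood of $x_0$, with $\widetilde G_1=F$. The interiors of finitely many of these neighborhoods cover $C$.

Apply Proposition \ref{localize}, with $\delta$ so small that each piece of $E$ meeting $C$ lies in one of them. On such a piece consider the jets $\widetilde G_{\tau(x,t)}(x)$, and outside $E$ consider $F(x)$. Near $C$ these fit together continuously, and their values lie in a compact subset of $\cR'$ which is independent of $\delta$. For small $\delta$ they can therefore be perturbed to a lift of $G'_t$ which lies in $\cR'$, ends at $F'$ and is constant in $t$ near $B$. Slide $F'$ back along this lift, shortening the rotation accordingly. We slide all the way near $C$, and not at all outside a slightly larger neighborhood.
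\end{proof}

\section{Lowering the corank}\label{sec:corank}

\subsection{The local model}
Let $\ell$ be a plane of corank $k\geq2$. Choose a chart of type $n$ in which $\ell$ is the graph of a diagonal matrix whose first and last entries vanish. Let $I$ be the set of indices of the $n-k$ nonzero entries. For nearby matrices $X$ put
\[ \phi_i(X)=X_{ii}-X_{iI}X_{II}^{-1}X_{Ii},\qquad i=1,n. \]
Both functions vanish on the matrices of nullity at least $k$. The function $\phi_1$ does not involve the last row or column, and
\begin{equation}\label{schur}
d\phi_1(\dot X)=\dot X(v,v),\qquad v=e_1-X_{II}^{-1}X_{I1},\qquad |v|\geq1.
\end{equation}
As coordinates on $\Lambda$ near $\ell$, use those of $M$ and the entries of $X$, with $\phi_1,\phi_n$ in place of $X_{11},X_{nn}$. Let $Q_a$ be the open cube of radius $a$ about $\ell$. The slit cube
\[ Q_a^-=Q_a\setminus\{\phi_1=0,\ \phi_n\leq0\} \]
is star-shaped, and all its planes have corank less than $k$.

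\begin{lemma}\label{slit}
There is a constant $b>1$ such that the following holds for all small $a$. Suppose that $G(df)$ maps an open set $\Omega$ into $Q_a$, and that the zero set of $\phi_1$ in $\Omega$ is compact. Then there are arbitrarily $C^1$-small functions $h$, supported in a fixed compact subset of $\Omega$, such that the Gauss map of $f+\nu h$ sends $\Omega$ into $Q_{ba}$ for $\nu\in[0,1]$, and into $Q_{ba}^-$ for $\nu=1$.
\end{lemma}

\begin{proof}
Let $\Omega_0\subset\Omega$ be a compact neighborhood of the zero set. Choose $c:\Omega\to[0,4a]$ with compact support and equal to $4a$ near $\Omega_0$. Define $h$ by \eqref{corrugation}, with $s=q_n$ and $\rho\ll\kappa^2\ll1$. The rescaled cells which meet $\Omega_0$ lift, together with their doubles, to the region where $c=4a$. We may mark these lifts independently. All other cells are unmarked.

By \eqref{second}, adding $\Hess h$ translates the coordinate $\phi_n$ by $c\,w_{ss}$, up to an error $O(\kappa)$ in all coordinates. So $b=4\sup|w_{ss}|+2$ gives the first assertion. Moreover, whatever the marking, the new zeros of $\phi_1$ lie in $\Omega_0$. At points of $\Omega_0$ outside the cells the new value of $\phi_n$ is at least $-a+2a-O(\kappa)>0$.

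It remains to choose the marking so that $\phi_1$ has no zeros on the cells meeting $\Omega_0$. Let $X_0$ be the original matrix at one point of such a cell, and let $v$ be its vector from \eqref{schur}. By \eqref{second}, the new value of $\phi_1$ on the cell is
\[ \phi_1(X_0)+4a\kappa^2\,w_{\hat x\hat x}(v,v)+O(\kappa^4+\rho). \]
Put $e=\phi_1(X_0)-8aK\kappa^2|v|^2$. By Lemma \ref{model}, this value is greater than $e$ throughout the cell if the cell is unmarked, and less than $e$ throughout the cell if it is marked. We mark the cell exactly when $e<0$.
\end{proof}

\subsection{Removing the top corank}

\begin{proposition}\label{corank}
Let $k\geq2$ and let $C\subset V$ be compact. Suppose that on $C$ all the planes $G_t$ have corank at most $k$, and that $G_1$ has corank less than $k$. Then by a deformation we can make all the planes $G_t$ on $C$, including $G_0=G(df)$, have corank less than $k$.
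\end{proposition}

\begin{proof}
Apply Lemma \ref{definite}. The track $\gamma$ of a point $x_0\in C$ has corank $k$ at finitely many times $t_j<1$, and at none if it is constant. Around each $\gamma(t_j)$ choose cubes $Q_j\subset\widehat Q_j$, of radii $a$ and $ba$ as in Lemma \ref{slit}, and much smaller than the allowed size $\ve$ of the deformation. By \eqref{schur}, the function $\phi_1\circ\gamma$ is strictly monotone on each side of $t_j$. Hence there are disjoint closed intervals $T_j\subset[0,1)$, neighborhoods of the $t_j$ in $[0,1]$, such that every pair $(t,\ell)$ with $\ell$ close enough to $\gamma(t)$ satisfies:
\begin{enumerate}
\item $\ell\in Q_j$ if $t\in T_j$;
\item $\phi_1(\ell)\neq0$ if $t$ is a frontier point of $T_j$ in $[0,1]$;
\item $\ell$ has corank less than $k$ if $t$ is not interior to any $T_j$.
\end{enumerate}
The required closeness holds for the tracks of all points near $x_0$. Cover $C$ by finitely many such neighborhoods, and apply Proposition \ref{localize} with small $\delta$. Then $G'_t$ has corank less than $k$ on $C\setminus E$. For each piece $E'$ meeting $C$ there is an $x_0$ such that (1)--(3) hold for all the pairs $(\tau(x,t),G'_t(x))$ with $x\in E'$.

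By (3), it remains to treat the disjoint compact sets
\[ W_j=\{(x,t)\in E'\times[0,1]:\ \tau(x,t)\in T_j\}. \]
They miss $t=1$, and they lie over the interior of $E'$ because $\tau=1$ outside $E$. By (1) and (2), the rotation maps $W_j$ into $Q_j$, and it maps the frontier of $W_j$ in $V\times[0,1]$ into $Q_j^-$. For the same reason Lemma \ref{slit} applies to $f'$ on the open set of those $x\in E'$ for which $\tau(x)$ is interior to $T_j$.

Since $\widehat Q_j$ is convex, we can accompany $f'+\nu h$ by a homotopy of the rotation on $W_j$ which stays in $\widehat Q_j$ and is fixed on the frontier. At the end, both the frontier and $W_j\cap\{t=0\}$ are mapped into $\widehat Q_j^-$. This set is open and contractible, so these values extend to a map $W_j\to\widehat Q_j^-$. Deform the rotation linearly to this map. The slit involves only the matrix coordinates, so the extension and the deformation can be made without moving the base points.
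\end{proof}

\section{Integrating the higher jets}\label{sec:jets}

\subsection{Moves in a chart}
In this section the formal solution is holonomic near $B$. We are given a compact set $C\subset V\setminus A$, and a small neighborhood $\Omega$ of $C$ over which the formal solution is aligned and graphical in a chart of type $r\geq1$. Write $(\hat x,s)=(z,\hat q,s)$, and let $u$ be a local function defining $f$.

Let $P$ be the space of polynomials in $s\in\bR^r$ with terms of degrees $2,\dots,m$. The pure $s$-derivatives of a function $h$ form a map $jh:\Omega\to P$, and those recorded by $F$ form a map $\sigma:\Omega\to P$. By the definition of a class, there is an open set $R\subset P$ such that a graphical jet lies in $\cR$ exactly when its pure part lies in $R$. We say that $\sigma$ is \emph{integrated} on a set if $\sigma=ju$ near its intersection with $\Omega$. The \emph{defect} is the norm of the quadratic part of $\sigma-ju$. Initially it is zero.

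A \emph{move} replaces $u$ by $u+h$ and deforms $\sigma$ inside $R$, both with compact support in $\Omega$. It is \emph{small} if $\|h\|_{C^2}$ is small and the defect stays small. Small moves give $\ve$-deformations: keep the remaining coordinates of the difference between $F$ and the jet of $f$ unchanged, and use straight segments as tracks. These remaining coordinates are unconstrained, so we may first deform them to zero near $C$. The formal solution is then holonomic near every point of $B\cup C$ at which $\sigma$ is integrated.

\subsection{Boardman strata}
For $r\geq2$ let $Y\subset P$ consist of the polynomials without quadratic terms. For $r=1$ let it consist of those without quadratic or cubic terms. In both cases $Y$ is a linear subspace of codimension greater than $r$. The next lemma records what we need from \cite{Bo} and \cite{To}.

\begin{lemma}\label{boardman}
For $m$ large there are an algebraic set $W\subset P$ of codimension greater than $\dim V$ and closed sets $\varnothing=Y_0\subset\dots\subset Y_l=Y$ with the following property. If $S_i=Y_i\setminus Y_{i-1}$ is not contained in $W$, then there are an open set $N_i$ with $S_i\subset N_i\subset P\setminus Y_{i-1}$ and a submersion $\psi:N_i\to\bR^r$ vanishing on $S_i$, such that for every function $u$
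\begin{equation}\label{identity}
\partial_s(\psi\circ ju)=\mathrm{id}\quad\text{wherever }ju\in S_i.
\end{equation}
\end{lemma}

\begin{proof}
For a list $\Phi$ of polynomial functions of the derivatives of $u$, let $D\Phi$ be the matrix of its total derivatives with respect to $s$. Let $\Phi_1$ list the coordinates which define $Y$. Given $u\in Y$, let $r_k$ be the rank of $D\Phi_k$ at $u$, and obtain $\Phi_{k+1}$ by adding to $\Phi_k$ the minors of $D\Phi_k$ of size $r_k+1$. The list $\Phi_k$ depends only on $r_1,\dots,r_{k-1}$ and vanishes at $u$.

Fix $N$ and take $m\geq N+5$. The symbol $(r_1,\dots,r_N)$ is lower semicontinuous on $Y$ for the lexicographic order. Let the $Y_i$ be its sublevel sets. On a stratum with $r_N=r$, put $\Phi=\Phi_N$ and $\psi=(D\Phi^TD\Phi)^{-1}D\Phi^T\Phi$. This satisfies \eqref{identity}, and hence is a submersion near the stratum.

Let $I_k\subset\bR[[s]]$ be the ideal generated by $\Phi_k\circ ju$. Suppose it has finite codimension and $r_k<r$. In suitable formal coordinates it is generated by $s_1,\dots,s_{r_k}$ and a nonzero ideal of series of order at least two in the other variables. The ideal $I_{k+1}$ contains the partial derivatives of these series, so it is strictly larger. Hence $r_N=r$ outside the set $W_N\subset Y$ where $I_1$ has codimension greater than $N$. This set is algebraic, since the condition can be tested modulo terms of degree $N+1$.

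For any polynomial $u\in Y$ and large $a$, the ideal $I_1$ of $u+\sum s_i^a$ has finite codimension, because it contains polynomials with top degree terms $s_1^{a-2},\dots,s_r^{a-2}$. So no irreducible component of $W_N$ has its full preimage contained in all the later sets $W_{N'}$. The codimension of $W_N$ therefore tends to infinity. Take $W=W_N$ with $N$ large.
\end{proof}

\subsection{Integration along the strata}

\begin{proposition}\label{deep}
For $m$ as in Lemma \ref{boardman}, there are arbitrarily small moves after which $\sigma$ is integrated on $B\cup(C\cap\sigma^{-1}(Y))$.
\end{proposition}

\begin{proof}
Let $h$ be a small generic element of $P$, cut off outside a neighborhood of $C$. Add $h$ to $u$ and $jh$ to $\sigma$. By transversality $\sigma(C)$ now misses $W$. This will persist, since all further changes of $\sigma$ are arbitrarily $C^0$-small.

Suppose that $\sigma$ is integrated on $B'=B\cup(C\cap\sigma^{-1}(Y_{i-1}))$, that the defect is at most $e$, and that $S_i\not\subset W$. We will pass from $Y_{i-1}$ to $Y_i$ by a move supported away from $B'$, with $\|h\|_{C^2}$ at most $K_2e$ plus an arbitrarily small amount. The constant $K_2$ depends only on $\dim V$. There are finitely many strata and initially $e=0$, so this proves the proposition.

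Let $O$ be the open set on which $\sigma$ is integrated, and let $T=C\cap\sigma^{-1}(S_i)$. The set $T\setminus O$ is compact. Choose $\beta:\Omega\to[0,1]$ equal to $1$ near it, and a compact neighborhood $\Theta\subset\sigma^{-1}(N_i)\setminus B'$ of $\supp\beta$. Consider the $\bR^r$-valued form
\[ \alpha=\beta\,ds+(1-\beta)\,d(\psi\circ\sigma). \]
By \eqref{identity}, its $s$-part is the identity at every point of $T$. The sets $O,T$ and the form $\alpha$ stay fixed while $\sigma$ is changed.

\emph{Step 1. Making the stratum horizontal.} We claim that for any $\eta>0$ we can change $\sigma$ by less than $\eta$, in the interior of $\Theta$, so that for some compact set $E$
\begin{equation}\label{horizontal}
|d(\psi\circ\sigma)-\alpha|<\eta\ \text{ on }\Theta\setminus E,\qquad \sigma(E)\cap Y=\varnothing.
\end{equation}
Apply Lemma \ref{push}(2) successively to the components of $\alpha-d(\psi\circ\sigma)$. This gives an arbitrarily small map $g$ and an arbitrarily sparse set $E$. As $\psi$ is a submersion, a small change of $\sigma$ adds $g$ to $\psi\circ\sigma$. The first condition follows.

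The fibres of $\psi$ have larger dimension than $Y$. So each point of $N_i$ has a neighborhood which is carried off $Y$ by a flow along these fibres that moves points by less than $\eta/2$. Before choosing $g$ and $E$, cover $\sigma(\Theta)$ by finitely many such neighborhoods. We may then assume that each piece of $E$ is mapped into one of them. Apply the corresponding flow, with its time cut off near that piece. This gives the second condition and does not change $\psi\circ\sigma$.

\emph{Step 2. Taylor expansion.} For the new $\sigma$ put $T'=C\cap\Theta\cap\sigma^{-1}(S_i)$. This compact set misses $E$, and for small $\eta$ it lies in any given neighborhood of $T\cap\Theta$. By \eqref{horizontal}, the matrix $\partial_s(\psi\circ\sigma)$ is close to the identity on $T'$. Hence near $T'$ the set $\Pi=\{\psi\circ\sigma=0\}$ is locally a graph $s=\pi(\hat x)$, with $|d\pi|$ bounded independently of $\eta$. At points of $T'$ where $\beta=1$ we have $|d\pi|\leq1$. The other points of $T'$ lie in $O$, where the defect is at most $\eta$. Therefore
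\begin{equation}\label{slope}
(1+|d\pi|^2)\cdot\text{defect}\leq2e+O(\eta)\quad\text{on $\Pi$ near }T'.
\end{equation}

Put $y=s-\pi(\hat x)$, and let $\Delta_{\hat x}\in P$ be the value of $\sigma-ju$ at $(\hat x,\pi(\hat x))$. Let $\beta_1$ be a cutoff function on $\Pi$, equal to $1$ near $T'$ and supported close to $T'$. Let $\chi$ be a fixed cutoff function on $\bR^r$, equal to $1$ near the origin. In a thin tubular neighborhood of $\Pi$ set
\[ h=\beta_1(\hat x)\,\chi(y/\rho)\,\Delta_{\hat x}(y). \]
The polynomial $\Delta_{\hat x}$ starts in degree two. So the only terms in the $2$-jet of $h$ which are not $O(\rho)$ come from its quadratic part, with both derivatives falling on $y$. By \eqref{slope}, $\|h\|_{C^2}\leq K_2e+O(\eta)+O(\rho)$, where $\rho$ is chosen last. Moreover $j(u+h)=\sigma$ on $\Pi$ near $T'$.

\emph{Step 3. Interpolation.} Replace $\sigma$ by $\sigma'=(1-\beta_2)\sigma+\beta_2\,j(u+h)$, where $\beta_2:\Omega\to[0,1]$ equals $1$ near $T'$ and is supported in a still smaller neighborhood. This change is arbitrarily small. On that neighborhood
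\[ \psi\circ\sigma'=\Big((1-\beta_2)\,\partial_s(\psi\circ\sigma)+\beta_2\,\partial_s\big(\psi\circ j(u+h)\big)\Big)y+O(|y|^2), \]
with a bound on the remainder which is independent of $\beta_2$. Both matrices are close to the identity, the second by \eqref{identity}. So $\psi\circ\sigma'$ vanishes there only on $\Pi$, where $\sigma'=\sigma$. Thus the preimage of $S_i$ has not changed.

By construction $\sigma'=j(u+h)$ near $T'$. Near the other points of $C\cap\sigma^{-1}(S_i)$ we have $\sigma'=\sigma=ju$ and $h=0$. No new points are mapped to $Y_{i-1}$, since all changes took place inside $N_i$. This completes the inductive step.
\end{proof}

\subsection{Integration along the folds}

\begin{proposition}\label{folds}
Let $r=1$ and let $\cR$ contain both kinds of pleats. If the defect is zero and $\sigma(C)\cap Y=\varnothing$, then there are arbitrarily small moves after which $\sigma$ is integrated on $B\cup C$.
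\end{proposition}

\begin{proof}
Write $\sigma=(\lambda,\sigma_1,\sigma_2,\dots)$, where $\lambda=u_{ss}$ and $\sigma_i$ stands for $\partial_s^i\lambda$. An element of $P$ lies in $R$ whenever its first three components do not all vanish. Our homotopies will be fixed near $B$. It is enough to check that they stay in $R$ on $C$, since they can then be cut off outside a neighborhood of $C$.

On $C\cap\{\lambda=0\}$ we have $\sigma_1\neq0$. Let $T$ be the compact part where $\sigma_1>0$. The other part is treated at the same time, with the signs reversed. Let $O$ be the open set where $\sigma$ is integrated. Near $T\cap O$ the set $\{\lambda=0\}$ is a hypersurface transverse to $\partial_s$, so functions on it can be extended to be independent of $s$. We can therefore choose a function $y$, a neighborhood $N$ of $T$, and $\beta_1,\beta_2,\beta_3:\Omega\to[0,1]$ with compact support in $\{\sigma_1>0\}\setminus B$, such that:
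\begin{itemize}
\item $\beta_1=1$ near $T\setminus O$, and $\beta_{i+1}=1$ on $\supp\beta_i$;
\item $\partial_s\beta_2=0$ and $\partial_sy=1$ on $N$;
\item on $N\cap\supp(1-\beta_1)$ the map $\sigma$ is integrated and $|y|\leq\mathrm{const}\cdot|\lambda|$.
\end{itemize}
For $a,k>0$ put $b=a\beta_2$ and $h=-k^{-2}b\sin ky$. Then $\|h\|_{C^2}=O(a)$ uniformly in $k\geq1$. Fix $a$ so small that $|\lambda|>a+|h_{ss}|$ on $(C\cap\supp\beta_3)\setminus N$ for all such $k$. Consider
\[ \sigma^k=\big(\lambda+b\sin ky,\ (1-\beta_1)\sigma_1+bk\cos ky,\ (1-\beta_3)\sigma_2-bk^2\sin ky,\ \sigma_3,\dots\big). \]

For every $k>0$ this map lies in $R$ on $C$. Where $b=0$, its first two components are $(\lambda,\sigma_1)\neq0$. Where $b>0$, the vanishing of the first and third components forces $\sin ky=\lambda=0$. If then $\beta_1<1$, we have $y=0$ and the second component is positive. If $\beta_1=1$, it equals $\pm ak$. For small $k$ the second component is positive on $\supp\beta_3$, so $\sigma^k$ is joined to $\sigma$ by a linear homotopy. We follow this homotopy and then increase $k$.

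For large $k$ we continue linearly to $\sigma'=(1-\beta_1)\sigma+\beta_1\,ju+jh$. On $C\cap\supp\beta_3$ the first component can vanish only in $N$. There the first three components at time $\nu$ are
\[ \lambda+b\sin ky,\qquad (1-\beta_1)\sigma_1+\nu\beta_1\lambda_s+bk\cos ky,\qquad O(1)-bk^2\sin ky. \]
Suppose the first and third vanish. Then $b\sin ky$ and $\lambda$ are $O(k^{-2})$. If $\beta_1>0$, then $b=a$ and the second component is $\pm ak+O(1)\neq0$. If $\beta_1=0$, then $y=O(k^{-2})$, so $\cos ky>0$ and the second component is positive.

The first component of $\sigma'$ is $(u+h)_{ss}$, and $\sigma'=j(u+h)$ near each of its zeros in $C$. So a last linear homotopy takes $\sigma'$ to $j(u+h)$ inside $R$. The defect has been $O(a)$ throughout.
\end{proof}

\section{The $h$-principle}\label{sec:proof}

\subsection{Induction on the corank}

\begin{proof}[Proof of Theorem \ref{main}]
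Replacing $\cR$ by its preimage in a higher jet space and lifting $F$, we may assume that $m$ is large enough for Lemma \ref{boardman} for all $r\leq n$. We prove the following statement by induction on $r$.

\smallskip
$(H_r)$ \emph{Let a formal solution be holonomic near $B$, and let $C\subset V\setminus A$ be a compact set on which all the planes $G_t$ have corank at most $r$. Then a deformation fixed near $A$ makes it holonomic near $B\cup C$.}
\smallskip

The theorem is $(H_n)$, with $B$ a small closed neighborhood of $A$ and $C=V\setminus\operatorname{int}B$.

For $r=0$, align near $C$ by Lemma \ref{align}. All jets over a transverse plane lie in $\cR$, so $F$ can be deformed to the jet of $f$ inside the fibres of $J\to\Lambda$.

Let $r\geq1$. If $\cR$ contains no jet of corank $r$, then $r\geq2$ and $G_1$ has corank less than $r$ on $C$. We conclude by Proposition \ref{corank} and $(H_{r-1})$.

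Otherwise $\cR$, being open, contains jets of every corank $k\leq r$. It then contains a jet over every plane of corank $k$, as one sees by choosing the same pure part in a chart of type $k$. So Lemma \ref{align} allows us to align near $C$. Write $C$ as a finite union of compact sets $C_i$, over each of which $f$ is graphical in one chart of type $r$. We take all subsequent deformations so small that the tracks over $C_i$ remain graphical in that chart. It now suffices to treat one $C_i$ at a time, adding it to $B$ afterwards.

Align again near $C_i$ and apply Proposition \ref{deep}. The result is holonomic near a closed neighborhood $B'$ of $B\cup(C_i\cap\sigma^{-1}(Y))$. On the compact set $C'=C_i\setminus\operatorname{int}B'$ the map $\sigma$ misses $Y$.

If $r\geq2$, this says that $G_1$ has corank less than $r$ on $C'$. Apply Proposition \ref{corank} and then $(H_{r-1})$, both with $B'$ and $C'$.

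If $r=1$, it says that on $C'$ the section $F$ lies in the class $\cR'$ of transverse jets and folds. The image of $\cR'$ consists of all planes of corank at most one. Apply Lemma \ref{align} with $\cR'$ and then Proposition \ref{folds}, again with $B'$ and $C'$.

In both cases the formal solution becomes holonomic near $B'\cup C'\supset B\cup C_i$.
\end{proof}

\subsection{The necessity of pleats}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\cF$ be the foliation of $T^*T^n$ along which $q_1,\dots,q_{n-1}$ and $p_n+q_n$ are locally constant, or its Legendrian lift. With $s=q_n$, the generating functions of the graph of $du$ come from $u+s^2/2$. The tangencies are the zeros of $\lambda=1+u_{ss}$.

Choose $u_0$ supported in a small cube, with $1+\partial_s^2u_0<0$ somewhere. Its graph, with the rotation $(1-t)\Hess u_0$ and any lift $F$, is a formal solution of every class. Suppose that the conclusion of Theorem \ref{main} holds for it in a class $\cR$. For small $\ve$ the resulting embedding is $C^0$-close to the original one and has graphical tangent planes. So it is the graph of a closed form, locally $du$, which is uniformly close to $du_0$. Outside a slightly larger cube its tangent planes are almost horizontal, so $\lambda>0$ there. By the mean value theorem for $s+u_s$, we have $\lambda<0$ somewhere.

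Take a point of the compact set $\{\lambda\leq0\}$ at which $q_1$ is largest. Then $\lambda$ vanishes at this point and is nonnegative along the $s$-line through it. The generating function there is $cs^4+O(s^5)$ with $c\geq0$. Its jet lies in $\cR$ and is a limit of pleats of type $s^4$. Since $\cR$ is open, it contains these pleats. Reversing the signs of $s^2/2$ and $u_0$ gives the example for the type $-s^4$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{whe}]
Represent a relative homotopy class by a smooth family of formal solutions over a disk $Z$, holonomic near $\partial Z$. The tracks form a compact subset of $\cU$. Apply Theorem \ref{main} with $A=\partial Z\times L$, and with $\ve$ smaller than the distance from this set to the complement of $\cU$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pleats}]
Over the hypersurface of planes of corank one, the jets of type $s^4$ form a bundle whose fibres are convex in any chart of type $1$. Choose a section, and extend it to a section of $J$ over all planes of corank at most one. This lifts the given plane field to the class of transverse jets, folds and pleats. Now apply Theorem \ref{main}.
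\end{proof}

\begin{proof}[Proof of Corollary \ref{hessian}]
Foliate $J^1T^n$ by the $1$-jets of locally defined affine functions, and let $\cR$ be the class of corank at most $k$. Suppose we are given a family of maps $T^n\to X_k$ over a disk $Z$, which near $\partial Z$ consists of the Hessians of functions $u_z$. Extend $u_z$ arbitrarily over $Z$, rotate the Hessians linearly to the given family, and choose a lift $F$ which is holonomic near $\partial Z$. For small $\ve$, all the Legendrians $f_\nu$ produced by Theorem \ref{main} project diffeomorphically to $T^n$, so they are $1$-jets of functions. The final functions extend the boundary family. The fields $G_{\nu,1}$, read in the coordinates $q\circ f_\nu$, give a homotopy in $X_k$ from the given family to their Hessians, fixed near $\partial Z$.
\end{proof}

\subsection{Final remarks}

\begin{remark}
Let $\mathcal L$ be the space of Legendrian knots in $\bR^3$, and let $\mathcal M$ be the subspace of those whose fronts have only cusps and embryos. These are the folds and pleats. It is observed in \cite{AG2} that $\pi_2(\mathcal L,\mathcal M)\neq0$. For $m=4$ the fibre of this class over a point of $\bR^3$ is an $\bR^2$-bundle over the circle with one point removed. By Corollary \ref{whe}, $\mathcal M$ is therefore weakly equivalent to the homotopy pullback of
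\[ \mathcal L\longrightarrow\Map(S^1,S^1)\longleftarrow\Map(S^1,S^1\vee S^2). \]
\end{remark}

\begin{remark}
Suppose that $n\geq2$ and $G_1\pitchfork\cF$. Applying Proposition \ref{corank} for $k=n,\dots,2$ makes the whole rotation have corank at most one. After a generic perturbation this is the hypothesis of \cite[Theorem B]{En}, which then reduces the tangencies to double folds. This recovers the non-parametric theorem of \cite{AG2}. The control of the tangent planes is lost only in this last step, as Theorem \ref{sharp} shows it must be.
\end{remark}

\end{document}
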